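\documentclass{amsart}
\usepackage{amssymb,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\setlist[enumerate,1]{label=\textnormal{(\arabic*)}}
\setlist[enumerate,2]{label=\textnormal{(\alph*)}}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\UHP}{\mathbb H}
\newcommand{\Jul}{\mathcal J}
\newcommand{\Fil}{\mathcal K}
\newcommand{\Bub}{\mathsf B}
\newcommand{\Limb}{\mathsf L}
\newcommand{\crit}{\mathsf c}
\newcommand{\iv}[2]{\langle #1,\,#2\rangle}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
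\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title[Uniform bounds for limbs]{Uniform bounds for limbs of neutral quadratic polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A limb of a quadratic polynomial with an irrationally neutral fixed point is the infinite tree of bubbles growing from a given bubble. We extend the uniform bounds of Dudko and Lim from single bubbles to entire limbs, for all irrational rotation numbers. A limb can be much larger than the bubble it grows from, but only by creeping along one specific older bubble. As a consequence, the Julia set is locally connected if and only if there is a Siegel disk bounded by a Jordan curve through the critical point. Moreover, every filled Julia set in the family is path connected, and is locally connected off the grand orbit of the Mother Hedgehog.
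\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\theta$ be irrational and let
\[
f(z)=f_\theta(z)=e^{2\pi i\theta}z+z^2 ,
\]
with Julia set $\Jul_\theta$ and filled Julia set $\Fil_\theta$. Dudko and Lyubich \cite{DL22} obtained control of the postcritical set of $f_\theta$ that is uniform in $\theta$. Dudko and Lim \cite{DLim} carried this control over to each individual \emph{bubble}, that is, to each iterated preimage of the Siegel disk. The Julia set, however, is built from infinite trees of bubbles, and a bound on each bubble does not say how far a tree can spread.

In this paper we bound the trees (Theorem~\ref{thm:A}). This determines when $\Jul_\theta$ is locally connected. Douady and Sullivan showed that local connectivity requires a Siegel disk whose boundary is a Jordan curve through the critical point; see \cite[\S18]{Mil}. We prove that this condition is also sufficient (Theorem~\ref{thm:C}).

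\subsection{Bubbles and limbs}

By symmetry we assume throughout that $\theta=[0;a_1,a_2,\dots]$ lies in $(0,\frac12)$. Its convergents are $p_n/q_n$, with $q_{-1}=0$ and $q_0=1$. Let $c_0=-e^{2\pi i\theta}/2$ be the critical point and let $\iota(z)=2c_0-z$, so that $f\circ\iota=f$.

The \emph{Mother Hedgehog} $H=H_\theta$ is the postcritical set together with its bounded complementary components. It is a continuum containing $0$ and $c_0$, and $f\colon H\to H$ is a homeomorphism (Theorem~\ref{thm:hedgehog}). Put $c_j=(f|_H)^j(c_0)$ for $j\in\Z$. When $\theta$ is of bounded type, $H$ is the closed Siegel disk.

\begin{definition}
Let $B_1=\iota(H)$. For $k\ge1$, the \emph{primary bubble} $B_k$ is the component of $f^{-(k-1)}(B_1)$ that meets $H$.

An \emph{address} is a word $w=(k_1,\dots,k_m)$ of positive integers; its \emph{generation} is $|w|=k_1+\dots+k_m$. Put $B_\emptyset=H$, and let the \emph{bubble} $B_{w,k}$ be the component of $f^{-|w|}(B_k)$ that meets $B_w$. Their common point is the \emph{root} of $B_{w,k}$.

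The \emph{limb} $L_w$ is the closure of the union of all bubbles whose address begins with $w$. An \emph{ascent} of $w$ is an index $i$ with $k_i<k_{i+1}$.
\end{definition}

Our $B_k$ is denoted by $B^{k-1}$ in \cite{DLim}, where bubbles of unbounded type are called hoglets. Let $\psi\colon\C\setminus H\to\C\setminus\overline\D$ be a Riemann map, and measure sets in this external coordinate:
\[
\size(X)=\diam\psi(X\setminus H).
\]
The main theorem of \cite{DLim} determines the size of each primary bubble up to a universal factor, and bounds the diameter of every other bubble in the hyperbolic metric of $\C\setminus H$. Here is the corresponding statement for limbs.

\begin{thmx}[Limb Bounds]\label{thm:A}
There are universal constants $K>1$ and $\lambda\in(0,1)$ such that the following holds for every irrational $\theta$.
\begin{enumerate}
\item Suppose $q_n<k\le q_{n+1}$ with $n\ge0$.
\begin{enumerate}
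\item Scale control: $\size(L_k)\le K\size(B_{k-q_n})$. If $k\ge q_n+q_{n-1}$, then
\[
\size(B_k)\le\size(L_k)\le K\size(B_k).
\]
\item Position control: For every $z\in L_k\setminus H$, either $\psi(z)$ is within Euclidean distance $K\size(B_k)$ of $\psi(B_k\setminus H)$, or $z$ is within hyperbolic distance $K$ of $B_{k-q_n}\setminus H$.
\end{enumerate}
\item Decay: If $w$ has $s\ge3$ ascents, then $L_w$ is disjoint from $H$ and its hyperbolic diameter is at most $K\lambda^s$.
\end{enumerate}
\end{thmx}

One might hope that $\size(L_k)\le K\size(B_k)$ for all $k$, and that $L_w$ is small whenever $w$ is long. Both statements are false, already for bounded type (Proposition~\ref{prop:sharp}). So the older bubble in (1) cannot be omitted, and in (2) the number of ascents cannot be replaced by the length of the address.

\subsection{The topology of the Julia set}

Write $w|m$ for the first $m$ letters of an infinite address $w$. We call a space locally connected at a point if the point has arbitrarily small connected neighborhoods.

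\begin{thmx}[Structure]\label{thm:B}
Let $\theta$ be any irrational.
\begin{enumerate}
\item For every infinite address $w$, the intersection $\bigcap_m L_{w|m}$ is a single point $e_w$.
\item $\Fil_\theta$ consists of $H$, the bubbles, and the points $e_w$.
\item $\Fil_\theta$ is locally connected at every point whose orbit avoids $H$.
\item $\Fil_\theta$ is path connected. If $0$ is a Cremer point, then any two points of $\Jul_\theta$ are joined by a unique arc in $\Jul_\theta$.
\end{enumerate}
\end{thmx}

\begin{thmx}[Local connectivity]\label{thm:C}
For every irrational $\theta$, the following are equivalent.
\begin{enumerate}
\item $\Jul_\theta$ is locally connected.
\item $H_\theta$ is locally connected.
\item $f_\theta$ has a Siegel disk whose boundary is a Jordan curve containing $c_0$.
\end{enumerate}
\end{thmx}

Condition (3) has been studied extensively. Call $\theta$ a \emph{Herman number} if every analytic circle diffeomorphism with rotation number $\theta$ is analytically linearizable. All Diophantine numbers are Herman.

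\begin{corx}\label{cor:D}\leavevmode
\begin{enumerate}
\item There is $N$ such that, if $a_n\ge N$ for all $n$, then $\Jul_\theta$ is locally connected if and only if $\theta$ is a Herman number.
\item Grant the theorem of the recent preprint \cite{JB} that quadratic Siegel disks are Jordan domains. Then $\Jul_\theta$ is locally connected if and only if $f_\theta$ has a Siegel disk with $c_0$ on its boundary. In particular, $\Jul_\theta$ is locally connected for every Herman number $\theta$.
\item A quadratic polynomial with a cycle of multiplier $e^{2\pi i\theta}$, of any period, has a locally connected Julia set if and only if $\Jul_\theta$ is locally connected.
\end{enumerate}
\end{corx}

Nothing else in the paper depends on \cite{JB}.

\subsection{Outline of the argument}

We prove uniform estimates for $\theta$ of bounded type and then pass to the limit. On the universal cover $\UHP$ of $\C\setminus H$, all inverse branches of $f$ are univalent self-maps of $\UHP$. We follow a point of $L_1$ as it is pulled back to $L_2,L_3,\dots$. Two properties survive pullback with no loss: being hyperbolically close to a bubble, and seeing a real interval at a definite angle.

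A constant factor is lost whenever the interval is cut by the critical value. At a near-parabolic level this could happen $a_{n+1}$ times. Lemma~\ref{lem:barrier} shows that the limb keeps away from the part of the real line responsible for these cuts, so the number of losses per level is bounded. The losses do not accumulate from level to level, because a point that sees an interval at an intermediate angle is close to a bubble rooted at one of its ends (Proposition~\ref{prop:induction}). Finally, each ascent forces a definite hyperbolic contraction, and this gives the decay.

\subsection{Remarks, earlier work, and open questions}

\subsubsection{Local connectivity}
Petersen \cite{Pe96} proved that $\Jul_\theta$ is locally connected for $\theta$ of bounded type, and Yampolsky \cite{Y99} gave a second proof. Petersen and Zakeri \cite{PZ04} extended this to $\log a_n=O(\sqrt n)$. These proofs transfer the result from a Blaschke model by surgery; we use no surgery beyond bounded type. For Cremer parameters of high type, points of local connectivity were found in \cite{BBCO}. The preprint \cite{ER} treats the external rays landing at a Cremer point.

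\subsubsection{Sources of the method}
The bounds of \cite{DL22,DLim} are inputs to our proof, and we do not reprove them. Organizing the Julia set by chains of bubbles goes back to \cite{Pe96}. The alternative that a backward orbit either follows the circle inside Poincar\'e neighborhoods or jumps to a bubble is the idea behind the complex bounds of \cite{Y99}. The closest uniform estimates known to us are the butterfly and lake bounds of Dudko, Lim and Lyubich \cite{DLL} for rescaled limits of return maps. They also rest on \cite{DLim}, and we do not use them.

\subsubsection{What is not proved}
The expected arithmetic statement is that $\Jul_\theta$ is locally connected \emph{exactly} for Herman numbers. Outside high type we do not prove that local connectivity forces $\theta$ to be Herman. Theorem~\ref{thm:C} reduces the statement to the assertion that $H_\theta$ is a Jordan disk exactly for Herman numbers. A proof of that assertion has been announced by Lim \cite[\S1.4.2]{Lim}.

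\section{Mother Hedgehogs and bubble bounds}

The symbols $\lesssim$, $\gtrsim$, $\asymp$ refer to universal constants.

\subsection{Mother Hedgehogs}

The next theorem is due to Dudko and Lyubich \cite[\S\S1.1--1.2]{DL22}, \cite{DL26}. For the form used here, see also \cite[\S2.2]{DLim} and \cite[\S1.2]{Lim}.

\begin{theorem}\label{thm:hedgehog}
For irrational $\theta$, the set $H_\theta$ is a full continuum containing $0$ and $c_0$, and $f_\theta$ maps it homeomorphically onto itself. It is a union of arcs issuing from $0$. It depends continuously on the irrational $\theta$ in the Hausdorff topology.
\end{theorem}

The boundary of a Siegel disk lies in the postcritical set, so $H$ contains the Siegel disk $Z$ if there is one.

Since $f|_H$ is injective, $B_1\cap H=\{c_0\}$. Thus $B_1$ is a full continuum containing no critical value of any iterate, and $f^{|w|}\colon B_w\to H$ is a homeomorphism. The root of $B_k$ is $c_{1-k}$. By induction on the length of $w$,
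\begin{equation}\label{eq:address}
f(B_{1,w})=B_w,\qquad f(B_{k+1,w})=B_{k,w},\qquad \iota(B_{1,k,w})=B_{k+1,w}.
\end{equation}
Hence the $2^{N-1}$ addresses of generation $N$ label the $2^{N-1}$ components of $f^{-(N-1)}(B_1)$. If distinct bubbles $B_w$, $B_{w'}$ meet and $|w|\le|w'|$, then applying $f^{|w|}$ shows that $w'=(w,k)$ for some $k$. So the bubbles form a tree. Limbs are continua, and they also satisfy \eqref{eq:address}.

\subsection{Uniform bounds}

Let $\theta$ be of bounded type. Then $H=\overline Z$ is a Jordan disk and $\psi$ extends to $\partial Z$. Put $\crit_j=\psi(c_j)$. For $n\ge0$, let $\mathcal D_n$ be the tiling of $\partial\D$ with vertices $\crit_{-j}$, $0\le j<q_{n+1}$.

\begin{theorem}[Real bounds {\cite{DL22}, \cite[\S3.1]{DLim}}]\label{thm:real}
Adjacent tiles of $\mathcal D_n$ have uniformly comparable lengths. So do a tile of $\mathcal D_n$ and a tile of $\mathcal D_{n+1}$ that lies in it and shares an endpoint with it. The lengths of the tiles of $\mathcal D_n$ decay exponentially in $n$, uniformly in $\theta$.
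\end{theorem}

\begin{theorem}[Bubble bounds {\cite[Theorem A, \S3.3, \S5]{DLim}}]\label{thm:bubble}
There is a universal $K$ with the following properties.
\begin{enumerate}
\item For $w\ne\emptyset$, the set $\psi(B_w)$ lies in a closed $K$-quasidisk disjoint from $\D$.
\item Apart from its root, $\psi(B_k)$ lies within hyperbolic distance $K$ of the radial ray landing at that root. Moreover, $\size(B_1)\asymp1$, and $\size(B_k)\asymp|\crit_{1-k}-\crit_{1-k+q_n}|$ for $q_n<k\le q_{n+1}$, $n\ge0$.
\item Non-primary bubbles have hyperbolic diameter at most $K$.
\item $\dist(z,Z)\ge|z-c_0|/K$ for $z\in B_1$.
\end{enumerate}
\end{theorem}

Item (4) is established in \cite[\S3.3]{DLim} on the way to (2).

\section{The external map}\label{sec:external}

From here until \S\ref{ss:limit}, $\theta$ is of bounded type. Normalize $\psi(c_1)=1$ and put
\[
\Pi(z)=\psi^{-1}(e^{-2\pi iz}),\qquad \Pi\colon\overline\UHP\to\C\setminus Z .
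\]
There is an increasing homeomorphism $h\colon\R\to\R$ with
\[
h(0)=0,\qquad h(t+1)=h(t)+1,\qquad f(\Pi(h(t)))=\Pi(h(t-\theta)).
\]
We call $t$ the \emph{combinatorial coordinate}, and write $\iv{s}{t}$ for the closed interval with endpoints $h(s)$ and $h(t)$, in either order. The integers are the lifts of the critical value.

Let $\delta_n=q_n\theta-p_n$ and $l_n=|\delta_n|$, so that $\delta_{-1}=-1$. The signs of $\delta_n$ alternate and $l_{n-1}=a_{n+1}l_n+l_{n+1}$. The distance from $j\theta$ to $\Z$ satisfies
\begin{equation}\label{eq:best}
\|j\theta\|\ge l_n\qquad\text{for }1\le j<q_{n+1}.
\end{equation}
A \emph{root of generation} $k\ge1$ is a number $t\in k\theta+\Z$. The \emph{level} of $t$, and of $k$, is the $n\ge-1$ with $q_n<k\le q_{n+1}$.

\subsection{Real a priori bounds}

Put $r_m(u)=h(u+l_m)-h(u)$ and $r_m=r_m(0)$.

\begin{lemma}\label{lem:real}
For all $m\ge-1$:
\begin{enumerate}
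\item $r_m(u)\asymp r_m(u')$ whenever $|u-u'|\le l_m$;
\item $r_m(u)\asymp r_{m+1}(u)$ whenever $u\in j\theta+\Z$ with $|j|\le3q_{m+1}$;
\item $r_m(u)\lesssim\lambda^m$ for a universal $\lambda<1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $m\ge0$. The tiles of $\mathcal D_m$ have combinatorial length $l_m$ or $l_m+l_{m+1}$. An interval $A$ of combinatorial length $l_m$ is covered by two adjacent tiles. It contains a vertex of $\mathcal D_m$, or a vertex of $\mathcal D_{m+1}$ adjacent to one. The tiles of $\mathcal D_{m+3}$ at this vertex have combinatorial length at most $l_{m+2}\le l_m/2$, so one of them lies in $A$. By Theorem~\ref{thm:real}, $A$ is comparable to the tiles of $\mathcal D_m$ that it meets.

This gives (1) and (3). It also gives (2) when $1\le j\le q_{m+1}$, since $u$ is then a vertex of $\mathcal D_m$. For the remaining $j$, shift $u$ by a bounded multiple of $\delta_{m+1}$ and use (1).

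Since $r_{-1}\equiv1$, it remains to show that $r_0(\theta)\gtrsim1$. The maximum principle gives $|\psi\circ f|\le|\psi|^2$. By Theorem~\ref{thm:bubble}(2), $\max_{B_1}|\psi|-1\asymp1$. Therefore $|\crit_{-1}-\crit_0|\asymp\size(B_2)\gtrsim1$.
\end{proof}

\subsection{Lifted bubbles and limbs}

For a root $t$ of generation $k$, let $\Bub(t)$ be the lift of $B_k$ attached to $\R$ at $h(t)$. Let $\Limb(t)$ be the tree of lifted bubbles growing from it, without taking the closure. Distinct trees are disjoint. Define $\rho=t$ on $\Limb(t)$.

From now on $d$ is the hyperbolic distance in $\UHP$. A point $z$ is \emph{$D$-close} to a set $X$ if $d(z,X\cap\UHP)\le D$. We write $\omega(z,J)$ for the harmonic measure of an interval $J$ seen from $z$; its elementary properties are listed in Appendix~\ref{sec:appendix}.

\begin{lemma}\label{lem:lift}
Let $t$ be a root of level $n$.
\begin{enumerate}
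\item $\diam\Bub(t)\asymp r_n(t)$, and $\Bub(t)\cap\UHP$ is at bounded hyperbolic Hausdorff distance from the vertical segment $h(t)+i(0,r_n(t)]$.
\item Lifts of non-primary bubbles have uniformly bounded hyperbolic diameter.
\item If $h(t)\in J$, $|J|\gtrsim r_n(t)$, and $z$ is $D$-close to $\Bub(t)$, then $\omega(z,J)\ge c(D)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\Fil_\theta\subset\{|z|\le2\}$ and $H\ni0,c_0$, the function $|\psi|$ is uniformly bounded on $\Fil_\theta$. Two points of a $K$-quasidisk are joined in it by a path whose length is comparable to their distance. By Theorem~\ref{thm:bubble}(1), lifting therefore changes Euclidean distances within $\psi(B_w)$ by a bounded factor.

Now (2) follows from Theorem~\ref{thm:bubble}(3). For $n\ge0$ we have $l_n<\frac12$, so by Lemma~\ref{lem:real}(1) the chord in Theorem~\ref{thm:bubble}(2) is comparable to $r_n(t)$. Hence $\diam\Bub(t)\asymp r_n(t)$ and $|z-h(t)|\lesssim\im z$ on $\Bub(t)$. As $\Bub(t)$ is connected, (1) follows. Item (3) follows from (1) and Lemma~\ref{lem:elementary}(1),(2).
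\end{proof}

\subsection{Inverse branches}

Let $U=\UHP\setminus\bigcup_{m\in\Z}\Bub(\theta+m)$. The map $f\circ\Pi\colon U\to\C\setminus H$ is a universal covering. So there is a conformal isomorphism $\Psi\colon\UHP\to U$ with $f\circ\Pi\circ\Psi=\Pi$. It extends continuously to $\R$, and we can normalize it so that
\[
\Psi(z+2)=\Psi(z)+1,\qquad \Psi([0,1])=\partial\Bub(\theta),\qquad \Psi(h(t))=h(t+\theta)\ \text{ for }t\in[-1,0].
\]

A \emph{branch of order} $N$ is a composition of $N$ copies of $\Psi$ with integer translations. It is univalent, does not increase $d$, and maps lifted bubbles onto lifted bubbles. Its image omits the lifted bubbles of generation at most $N$. A branch \emph{translates} an interval if it acts there as a translation in the combinatorial coordinate.

On the trees we have $\rho\circ\Psi=\tau\circ\rho$, where
\[
\tau(t)=t+\theta\ \text{ on }[-1,0],\qquad \tau(t)=\theta\ \text{ on }[0,1],\qquad \tau(t+2)=\tau(t)+1 .
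\]
Hence every branch $g$ satisfies $\rho\circ g=\tau_g\circ\rho$ for a non-decreasing function $\tau_g$.

For a root $t\in(m-1,m)$, where $m\in\Z$, let $P_t(z)=\Psi(z-m)+m$. This branch translates $[m-1,m]$ by $\theta$. It maps $\Limb(u)$ onto $\Limb(u+\theta)$ for every root $u\in(m-1,m)$. It sends bubbles rooted in the two neighboring unit intervals to non-primary bubbles. For $z\in\Limb(t)$ we write
\[
P^bz=P_{t+(b-1)\theta}\circ\dots\circ P_t(z)\in\Limb(t+b\theta).
\]

For a root $t$ of generation $k$, let $\Psi_t$ be $P_{(k-1)\theta}\circ\dots\circ P_\theta\circ\Psi$, followed by the integer translation that takes $k\theta$ to $t$. The next lemma is immediate from the definitions and \eqref{eq:best}.

\begin{lemma}\label{lem:branch}
We have $\Psi_t([0,1])=\partial\Bub(t)$, and $\tau_{\Psi_t}=t$ on $[0,1]$. Let $0<s\le1$.
\begin{enumerate}
\item If no interval $(j\theta-s,j\theta)$ with $1\le j<k$ contains an integer, then $\Psi_t$ translates $\iv{-s}{0}$ onto $\iv{t-s}{t}$.
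\item If no interval $(j\theta,j\theta+s)$ with $1\le j<k$ contains an integer, then $\Psi_t$ translates $\iv{1}{1+s}$ onto $\iv{t}{t+s}$.
\end{enumerate}
Both hypotheses hold if $k\le q_{n+1}$ and $s\le l_n$.
\end{lemma}

\begin{lemma}\label{lem:jump}
If a branch $g$ maps an interval $J$ into $\Bub(t)$ and $\omega(z,J)\ge\epsilon$, then $g(z)$ is $C(\epsilon)$-close to $\Bub(t)$.
\end{lemma}

\begin{proof}
Take the two intervals of length $\diam\Bub(t)$ with an endpoint at $h(t)$. By Lemmas~\ref{lem:lift}(3) and~\ref{lem:transfer}, each has harmonic measure $\gtrsim\epsilon$ from $g(z)$. Apply Lemmas~\ref{lem:elementary}(5) and~\ref{lem:lift}(1).
\end{proof}

\section{Harmonic measure from limbs}

We translate by integers without comment. Arguments that depend on the sign of $\delta_n$ are written for one sign. The other case is the mirror image, with $\Psi_t(z)$ and $\Psi_t(z+1)$ exchanged. For a root $t$ of level $n\ge0$, put
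\[
I(t)=\iv{t-l_n}{t+l_n}.
\]
Let $Q_n=q_{n-1}+q_n$. The goal of this section is the following theorem.

\begin{theorem}\label{thm:angles}
Let $t$ be a root of generation $k$ and level $n\ge0$, and let $z\in\Limb(t)\cap\UHP$.
\begin{enumerate}
\item If $k>Q_n$, then $\omega(z,I(t))\gtrsim1$.
\item If $k\le Q_n$, then $\omega(z,\iv{t-\delta_n}{t-\delta_{n-1}})\gtrsim1$, or $z$ is $O(1)$-close to $\Bub(t-\delta_n)$.
\end{enumerate}
\end{theorem}

The induction runs over the roots $t_n=\delta_{n-1}+\delta_n$, of generation $Q_n$. For $n\ge0$, put
\[
I_n=\iv{\delta_{n-1}}{t_n+\delta_n},\qquad J_n=\iv{t_n+\delta_n}{\delta_n},\qquad T_n=I_n\cup J_n=\iv{\delta_{n-1}}{\delta_n}.
\]
For $n\ge1$, the root $t_n$ has level $n$ and $I_n=I(t_n)$. By Lemmas~\ref{lem:real} and~\ref{lem:lift},
\begin{equation}\label{eq:scales}
|I_n|\asymp|T_n|\asymp\diam\Bub(\delta_n)\asymp\diam\Bub(t_n)\asymp r_n\asymp r_{n-1}.
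\end{equation}

\subsection{The top scale}

\begin{lemma}\label{lem:top}
There is a universal $\epsilon_0>0$ such that $\omega(z,\iv{t-1}{t+1})\ge\epsilon_0$ for every root $t$ and every $z\in\Limb(t)\cap\UHP$.
\end{lemma}

\begin{proof}
The function $\Psi(z)-z/2$ is $2$-periodic and bounded near $i\infty$. On $\R$ it is bounded by a universal constant $C$, by Lemma~\ref{lem:lift}(1). Hence it is bounded by $C$ everywhere. Since $|\tau(t)-t/2|\le1$, on the trees we get
\[
|\Psi(z)-\rho(\Psi(z))|\le\tfrac12|z-\rho(z)|+C+1 .
\]
Each point of a tree lies in a bubble of generation $1$, or is the $\Psi$-image of a point of a tree that has smaller generation. By induction, $|z-\rho(z)|\le R$ for a universal $R$.

Let $m_j$ be the infimum of $\omega(z,\iv{\rho(z)-2^j}{\rho(z)+2^j})$ over all non-real points $z$ of all trees. Then $m_j\ge\frac12$ once $2^j\ge2R+2$.

For $j\ge1$, the map $\Psi$ sends $\iv{t-2^j}{t+2^j}$ into the union of $\iv{\tau(t)-2^{j-1}}{\tau(t)+2^{j-1}}$ and the bubbles of generation $1$ rooted in that interval. Lemmas~\ref{lem:lift}(3) and~\ref{lem:transfer} give $m_{j-1}\gtrsim m_j$; points in bubbles of generation $1$ are covered directly by Lemma~\ref{lem:lift}(3). A bounded number of steps gives $m_0\gtrsim1$.
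\end{proof}

\subsection{A barrier}

\begin{lemma}[Barrier]\label{lem:barrier}
There is a universal $\eta>0$ such that $\omega(z,J_n)\le1-\eta$ for all $n\ge0$ and $z\in\Limb(t_n)\cap\UHP$.

Consequently, if $\omega(z,J_n)\ge\epsilon$, then $\omega(z,I_n)\ge c(\epsilon)$ or $z$ is $C(\epsilon)$-close to $\Bub(\delta_n)$.
\end{lemma}

\begin{proof}
Assume $\delta_{n-1}>0>\delta_n$. Let $t'=t_n+\delta_n$, a root of generation $N=q_{n-1}+2q_n$. Put $g=\Psi_{t'}$ and $J=\iv{-t_n}{0}$.

\smallskip
\noindent\emph{Step 1: $g$ translates $J$ onto $J_n$.}
Write an element of $j\theta+\Z$ as $a\delta_{n-1}+b\delta_n$ with $a,b\in\Z$, so that $j=aq_{n-1}+bq_n$. Suppose it lies in $(0,t_n)$, that is, $0<al_{n-1}-bl_n<l_{n-1}-l_n$. If $a\le0$, then $b<0$ and $j<0$. If $a\ge1$, then $b\ge2$ and $j\ge N$. So Lemma~\ref{lem:branch}(1) applies with $s=t_n$.

\smallskip
\noindent\emph{Step 2: for $x$ in the interior of $J$,}
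\begin{equation}\label{eq:derivative}
g'(x)\dist(x,\partial J)\gtrsim\dist(g(x),\partial J_n).
\end{equation}
By reflection, $g$ is univalent on $(\C\setminus\R)\cup\operatorname{int}J$. The endpoints $-t_n,0$ and their images $\delta_n,t'$ lie in sets $j\theta+\Z$ with $|j|\le3q_n$. So Lemma~\ref{lem:real}(2) applies at these four points for all $m\ge n-1$.

Write $x=h(y)$. Let $u$ be the endpoint of $[-t_n,0]$ nearer to $y$, and let $u'$ be the other endpoint. Choose $m\ge n-1$ with $l_{m+1}<|y-u|\le l_m$. Let $A\subset J$ join $x$ to the point at combinatorial distance $l_{m+3}$ from $u$. Since $2l_{m+3}\le l_{m+1}$, Lemma~\ref{lem:real} gives
\[
|A|\asymp\dist(A,h(u))\asymp|x-h(u)|\asymp r_m(u),\qquad |g(A)|\asymp|g(x)-h(u+t')|.
\]
Also $|x-h(u')|\gtrsim r_m(u)$. This is Lemma~\ref{lem:real}(1) if $|u-u'|\ge2l_m$. Otherwise $|x-h(u')|\gtrsim r_{m+1}(u')\asymp r_m(u')\asymp r_m(u)$. The Koebe distortion theorem now gives $g'(x)\asymp|g(A)|/|A|$, and \eqref{eq:derivative} follows.

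\smallskip
\noindent\emph{Step 3.}
Fix a universal $\kappa\in(0,1)$ so small that $\omega(z',J)>1-\epsilon_0$ whenever $z'\in\UHP$, $x\in J$ and $|z'-x|<\kappa\dist(x,\partial J)$. Suppose $\omega(z,J_n)>1-\eta$. By Lemma~\ref{lem:elementary}(6), $\re z=g(x)$ for some $x\in J$, and $\im z\le\tan(\pi\eta)\dist(g(x),\partial J_n)$. If $\eta$ is small, then \eqref{eq:derivative} and the Koebe one-quarter theorem show that $z=g(z')$ for a point $z'$ as above.

The point $z'$ lies in a tree, and $\tau_g(\rho(z'))=t_n>t'=\tau_g(1)$. Hence $\rho(z')>1$. Lemma~\ref{lem:top} then gives $\omega(z',[0,\infty))\ge\epsilon_0$. This contradicts $\omega(z',J)>1-\epsilon_0$.

\smallskip
For the last assertion, Lemma~\ref{lem:elementary}(4) puts $z$ close to a vertical segment of height $|J_n|\lesssim r_n$ at an endpoint of $J_n$. One endpoint belongs to $I_n$, and the other is the root of $\Bub(\delta_n)$. Now use \eqref{eq:scales}.
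\end{proof}

\subsection{Passing through one level}

By \eqref{eq:best}, if $t$ has level $n\ge0$ and generation less than $q_{n+1}$, then $P_t$ translates $I(t)$ onto $I(t+\theta)$. So by Lemma~\ref{lem:transfer},
\begin{equation}\label{eq:realpull}
\omega(Pz,I(t+\theta))\ge\omega(z,I(t)).
\end{equation}
The next two lemmas treat the remaining steps.

\begin{lemma}[Absorption]\label{lem:absorb}
Let $n\ge0$. If $z\in\Limb(t_n)$ is $D$-close to $\Bub(\delta_n)$, then $P^bz$ is $(D+C_0)$-close to $\Bub(t_n+b\theta)$ for all $b\ge1$. Here $C_0$ is universal.
\end{lemma}

\begin{proof}
The roots $t_n$ and $\delta_n$ lie in $(-1,1)$, on opposite sides of $0$. So $P_{t_n}$ maps $\Bub(\delta_n)$ to a non-primary bubble, which has bounded hyperbolic diameter. By \eqref{eq:scales} and Lemma~\ref{lem:lift}(1), some points of $\Bub(\delta_n)$ and $\Bub(t_n)$ are at bounded hyperbolic distance from each other. This proves the case $b=1$. The Schwarz lemma gives the rest.
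\end{proof}

\begin{lemma}[Crossing]\label{lem:cross}
Let $n\ge0$, $1\le b\le q_n$ and $t=\delta_{n+1}+b\theta$. The branch $P^b$ along $\Limb(\delta_{n+1})$ maps $\Bub(\delta_{n+1}-\delta_n)$ onto $\Bub(t-\delta_n)$. If $z\in\Limb(\delta_{n+1})$ and $\omega(z,I(\delta_{n+1}))\ge\epsilon$, then
\[
\omega(P^bz,\iv{t-\delta_{n+1}}{t-\delta_n})\ge\epsilon/2,\quad\text{or}\quad P^bz\text{ is $C(\epsilon)$-close to }\Bub(t-\delta_{n+1}).
\]
For $b=q_n$, the point $P^bz\in\Limb(t_{n+1})$ satisfies $\omega(P^bz,T_{n+1})\ge\frac12$ or is $C'(\epsilon)$-close to $\Bub(\delta_n)\cup\Bub(\delta_{n+1})$.
\end{lemma}

\begin{proof}
Assume $\delta_{n+1}>0>\delta_n$. By Lemma~\ref{lem:branch}, the branch $z\mapsto\Psi_{b\theta}(z+1)$ translates $\iv{0}{l_{n-1}}$ by $b\theta$, so it is the branch $P^b$. It maps $[-1,0]$ onto $\partial\Bub(b\theta)$. Now
\[
I(\delta_{n+1})=\iv{\delta_{n+1}+\delta_n}{0}\cup\iv{0}{\delta_{n+1}-\delta_n},\qquad \delta_{n+1}-\delta_n\le l_{n-1}.
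\]
One of the two pieces has harmonic measure at least $\epsilon/2$. Apply Lemma~\ref{lem:jump} to the first piece or Lemma~\ref{lem:transfer} to the second.

For $b=q_n$, an integer translation turns the interval in the statement into $T_{n+1}$ and the bubble $\Bub(t-\delta_{n+1})$ into $\Bub(\delta_n)$. If $\epsilon/2\le\omega(P^bz,T_{n+1})<\frac12$, use Lemmas~\ref{lem:elementary}(4) and~\ref{lem:lift}(1) together with \eqref{eq:scales}.
\end{proof}

\begin{lemma}\label{lem:levelzero}
Theorem~\ref{thm:angles} holds for $n=0$.
\end{lemma}

\begin{proof}
Since $Q_0=1$, only item (1) occurs. By \eqref{eq:realpull}, it suffices to treat generation $2$. Let $z\in\Limb(t_0)$, where $t_0=\theta-1$, so that $Pz=\Psi(z)$. By Lemma~\ref{lem:top}, the interval
\[
\iv{\theta-2}{\theta}=\iv{\theta-2}{-1}\cup I_0\cup J_0
\]
has harmonic measure at least $\epsilon_0$ from $z$. By Lemma~\ref{lem:barrier}, one of three cases holds.

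If $\omega(z,\iv{\theta-2}{-1})\gtrsim1$, then $\Psi(z)$ is $O(1)$-close to $\Bub(\theta-1)$ by Lemma~\ref{lem:jump}. If $z$ is $O(1)$-close to $\Bub(\delta_0)$, then $\Psi(z)$ is $O(1)$-close to $\Bub(2\theta-1)$ by Lemma~\ref{lem:absorb}. Both bubbles are rooted in $I(2\theta-1)$, which has length $\asymp1$. Finally, if $\omega(z,I_0)\gtrsim1$, we use that $\Psi$ translates $I_0$ onto $I(2\theta-1)$. In every case $\omega(\Psi(z),I(2\theta-1))\gtrsim1$.
\end{proof}

\begin{proposition}\label{prop:induction}
There are universal $D,D'$ such that, for all $n\ge1$, every $z\in\Limb(t_n)\cap\UHP$ satisfies one of the following:
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item $\omega(z,T_n)\ge\frac12$;
\item $z$ is $D$-close to $\Bub(\delta_{n-1})$;
\item $z$ is $D$-close to $\Bub(\delta_n)$;
\item $z$ is $D'$-close to $\Bub(t_n)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemmas~\ref{lem:levelzero} and~\ref{lem:cross}, one of (a), (b), (c) holds for $n=1$, with a universal constant $C_1$ in place of $D$.

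By Lemma~\ref{lem:barrier}, there are universal $\epsilon_1,C_2$ such that (a) implies that $z$ is $C_2$-close to $\Bub(\delta_n)$ or that
\begin{equation}\label{eq:aprime}
\omega(z,I_n)\ge\epsilon_1 .
\end{equation}
Set $D=\max\{C_1,C_2,C'(\epsilon_1)\}$ and $D'=D+C_0$.

Assume the statement for $n$. Every point of $\Limb(t_{n+1})\cap\UHP$ has the form $z^*=P^{Q_{n+1}-Q_n}z$ with $z\in\Limb(t_n)\cap\UHP$. The point $z$ satisfies \eqref{eq:aprime}, (b), (c) or (d).
\begin{itemize}
\item If \eqref{eq:aprime} holds, use \eqref{eq:realpull} up to generation $q_{n+1}$ and then Lemma~\ref{lem:cross}. The point $z^*$ satisfies (a), (b) or (c).
\item If (b) holds, note that $\Bub(\delta_{n-1})=\Bub(t_n-\delta_n)$ is rooted at an endpoint of $I(t_n)$. The pullback up to generation $q_{n+1}$ carries it to $\Bub(\delta_{n+1}-\delta_n)$, and Lemma~\ref{lem:cross} carries that bubble to $\Bub(\delta_{n+1})$. By the Schwarz lemma, $z^*$ satisfies (c).
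\item If (c) holds, then $z^*$ satisfies (d) by Lemma~\ref{lem:absorb}.
\item If (d) holds, then $z^*$ satisfies (d) by the Schwarz lemma.\qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:angles}]
Level $0$ is Lemma~\ref{lem:levelzero}. That lemma and Lemma~\ref{lem:cross} give item (2) at level $1$.

Let $n\ge1$ and $z\in\Limb(t_n)\cap\UHP$. Each of \eqref{eq:aprime}, (b) and (d) implies $\omega(z,I_n)\gtrsim1$, by Lemma~\ref{lem:lift}(3). In these cases, \eqref{eq:realpull} gives item (1) for the pullbacks of $z$ of generation $k\in(Q_n,q_{n+1}]$. Lemma~\ref{lem:cross} then gives item (2), at level $n+1$, for $k\in(q_{n+1},Q_{n+1}]$.

In case (c), each pullback $P^bz\in\Limb(t)$ with $b\ge1$ is $D'$-close to $\Bub(t)$. Both items then follow from Lemma~\ref{lem:lift}(3).
\end{proof}

\section{Limb bounds}

\subsection{Uniform size and position}

\begin{proof}[Proof of Theorem~\ref{thm:A}\textnormal{(1)} for bounded type]
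Let $t$ have generation $k$ and level $n\ge0$. The intervals in Theorem~\ref{thm:angles} contain $h(t)$ and have length $\asymp r_n(t)$. In item (2) this uses Lemma~\ref{lem:real}(2), which applies because $k\le2q_n$. By Lemma~\ref{lem:elementary}(3), each point of $\Limb(t)$ is within Euclidean distance $O(r_n(t))$ of $h(t)$, or else $k\le Q_n$ and the point is $O(1)$-close to $\Bub(t-\delta_n)$. Since $r_n(t)\asymp\size(B_k)$, projecting by $\Pi$ and taking closures gives (b).

The root $t-\delta_n$ has level at most $n$, so $\diam\Bub(t-\delta_n)\gtrsim r_n(t-\delta_n)\asymp r_n(t)$. This gives the first inequality in (a). The second holds for $k>Q_n$ because the second alternative does not occur. For $k=Q_n$ it follows from \eqref{eq:scales}.
\end{proof}

\subsection{Uniform decay}

Let $\{k\theta\}$ denote the fractional part of $k\theta$. Put
\[
\Phi_k=\Psi_{\{k\theta\}},\qquad \Bub_k=\Bub(\{k\theta\}),\qquad \Limb_k=\Limb(\{k\theta\}),\qquad \Limb_{k,w}=\Phi_k(\Limb_w).
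\]
Then $\Limb_{k,w}\subset\Limb_k$, and $\Pi(\Limb_w)$ is dense in $L_w$. Call a set $X\subset\UHP$ \emph{$\epsilon$-good} if $\omega(\cdot,[0,1])\ge\epsilon$ on $X$. In this subsection, diameters are hyperbolic.

\begin{lemma}\label{lem:good}
Let $X$ be $\epsilon$-good. For all $k,k'$:
\begin{enumerate}
\item $\diam\Phi_{k'}(\Phi_k(X))\le A(\epsilon)$;
\item if $\diam X\le A$, then $\diam\Phi_k(X)\le\nu\diam X$, where $\nu=\nu(\epsilon,A)<1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:jump}, every point of $\Phi_k(X)$ is $C(\epsilon)$-close to $\Bub_k$. Since $\Phi_{k'}(\Bub_k)$ is a non-primary bubble, (1) follows.

The image under $\Phi_k$ of a geodesic segment joining two points of $X$ is $(C(\epsilon)+A)$-close to $\Bub_k$, and $\Bub_k$ lies outside $\Phi_k(\UHP)$. At bounded distance from an omitted point, the inclusion $\Phi_k(\UHP)\to\UHP$ contracts hyperbolic metrics by a definite factor. This gives (2).
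\end{proof}

\begin{lemma}\label{lem:ascent}
Write $k^m$ for the word consisting of $m$ letters $k$.
\begin{enumerate}
\item There is a universal $\epsilon>0$ such that $\Limb_{k,j}$ is $\epsilon$-good whenever $k<j$.
\item If $k$ has level $n$, then $\Limb_{k^m}$ is $\epsilon'$-good for $m\ge a_{n+2}+2$, where $\epsilon'>0$ depends only on $a_{n+2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $E(s)=\iv{-s}{1+s}$. We first claim that if $j$ has level $n$, then
\begin{equation}\label{eq:flank}
\omega(\cdot,E(l_n))\gtrsim1\quad\text{on }\Limb_j\cap\UHP .
\end{equation}
For $n=-1$ this is Lemma~\ref{lem:top}. For $n\ge0$, apply Theorem~\ref{thm:angles} with $t=\{j\theta\}$. Clearly $E(l_n)$ contains $I(t)$, and hence the root of $\Bub(t-\delta_n)$.

When $j\le Q_n$, we must also check that $t'=t-\delta_{n-1}$ lies in $[-l_n,1+l_n]$. If $j<Q_n$, then $t'$ is a root of generation less than $q_n$. By \eqref{eq:best}, no integer lies strictly between $t'$ and $t$. If $j=Q_n$, then $t'\in\delta_n+\Z$, and the integer between $t'$ and $t$ is at distance $l_n$ from $t'$. This proves \eqref{eq:flank}.

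Now let $k\le q_{n+1}$ and $0\le s\le l_n$, and put $s'=\max\{0,s-\|k\theta\|\}$. By Lemma~\ref{lem:branch}, $\Phi_k$ maps $E(s)$ into $\Bub_k\cup E(s')$. Lemmas~\ref{lem:lift}(3) and~\ref{lem:transfer} give
\begin{equation}\label{eq:flankstep}
\omega(\Phi_k(z),E(s'))\gtrsim\omega(z,E(s)).
\end{equation}

If $k<j\le q_{n+1}$, then $\|k\theta\|\ge l_n$. So one application of \eqref{eq:flankstep} to \eqref{eq:flank} proves (1). If $k=j$, then $\|k\theta\|\ge l_{n+1}>l_n/(a_{n+2}+1)$. So $a_{n+2}+1$ applications prove (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}\textnormal{(2)} for bounded type]
Let $w=(k_1,\dots,k_m)$ and $X_j=\Limb_{k_j,\dots,k_m}$, so that $X_{j-1}=\Phi_{k_{j-1}}(X_j)$. If $j$ is an ascent, then $X_j$ is $\epsilon$-good by Lemma~\ref{lem:ascent}(1).

Let $i\ge3$ be the last ascent. By Lemma~\ref{lem:good}(1), $\diam X_{i-2}\le A(\epsilon)$. Further branches do not increase the diameter. By Lemma~\ref{lem:good}(2), each ascent $j$ with $2\le j\le i-2$ contributes a factor $\nu$. There are at least $s-3$ such ascents, so $\diam\Limb_w\le A(\epsilon)\nu^{s-3}$.
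\end{proof}

The same argument with Lemma~\ref{lem:ascent}(2) gives, for $k$ of level $n$ and $m\ge a_{n+2}+4$,
\begin{equation}\label{eq:constant}
\diam L_{k^m}\le C\mu^m ,
\end{equation}
where $C$ and $\mu<1$ depend only on $a_{n+2}$.

\subsection{All rotation numbers}\label{ss:limit}

\begin{proof}[Proof of Theorem~\ref{thm:A} in general]
Let $\theta_j$ have the same first $j$ digits as $\theta$ and all later digits equal to $1$. By Theorem~\ref{thm:hedgehog}, $H_{\theta_j}\to H$. By the Carath\'eodory kernel theorem, suitably normalized Riemann maps $\psi_j$ converge to $\psi$ locally uniformly off $H$. Their inverses and the hyperbolic metrics converge as well. Extend $|\psi_j|$ and $|\psi|$ by $1$ over the hedgehogs. By the maximum principle, $|\psi_j|\to|\psi|$ uniformly on bounded sets.

We have $B_1(\theta_j)\to B_1$, and each inverse branch of an iterate of $f$ is univalent near $B_1$. So every Hausdorff limit of $B_w(\theta_j)$ is a bubble of $f$ of generation $|w|$. It meets the limit of the parent bubble, and by induction on the length of $w$ it equals $B_w$. Thus every point of $L_w$ is a limit of points of $L_w(\theta_j)$. In particular,
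\[
\size L_k\le\liminf_j\size L_k(\theta_j).
\]
By Lemma~\ref{lem:lift}(1),
\[
\size B_k(\theta_j)\asymp\max_{B_k(\theta_j)}|\psi_j|-1\ \longrightarrow\ \max_{B_k}|\psi|-1\le\size B_k .
\]
So item (1) passes to the limit. In (b) we use that points at bounded hyperbolic distance from a fixed point outside $H$ stay in a compact subset of $\C\setminus H$. Item (2) passes to the limit for the same reason, because the root of $B_w$ is not in $H$.
\end{proof}

The estimate \eqref{eq:constant} passes to the limit in the same way. Lemmas~\ref{lem:real}(3) and~\ref{lem:lift}(1) also give, for every irrational $\theta$,
\begin{equation}\label{eq:bubbledecay}
\size(B_k)\lesssim\lambda^n\qquad\text{for $k$ of level $n$}.
\end{equation}

\section{The topology of the Julia set}

In this section $\theta$ is any irrational, and $\diam$ is Euclidean. On $\Fil_\theta\setminus H$, Euclidean distance is at most a universal multiple of hyperbolic distance, since $\C\setminus H\subset\C\setminus\{0,c_0\}$. We will use that if $X_i$ are continua and $\diam f^b(X_i)\to0$ for a fixed $b$, then $\diam X_i\to0$.

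\subsection{Shrinking of limbs}

\begin{lemma}\label{lem:nested}
For every infinite address $w$, we have $\diam L_{w|m}\to0$ as $m\to\infty$.
\end{lemma}

\begin{proof}
If $w$ has infinitely many ascents, apply Theorem~\ref{thm:A}(2). Otherwise $w$ is eventually non-increasing, hence of the form $(u,k,k,\dots)$. Then $f^{|u|}(L_{u,k^m})=L_{k^m}$, and \eqref{eq:constant} applies.
\end{proof}

This defines the points $e_w$ and proves Theorem~\ref{thm:B}(1).

\begin{lemma}\label{lem:young}
Let $k_i\to\infty$. After passing to a subsequence, there is $b\ge0$ such that the sets $f^b(L_{k_i})$ accumulate only on $H$. If $H$ is locally connected, then $\diam L_{k_i}\to0$ along this subsequence.
\end{lemma}

\begin{proof}
Write $k_i=q_{n_i}+b_i$, where $n_i$ is the level of $k_i$. If $b_i\to\infty$, then $\size(L_{k_i})\to0$ by Theorem~\ref{thm:A}(1a) and \eqref{eq:bubbledecay}, and we take $b=0$. Otherwise we may assume that $b_i=b$ is constant. Then $f^b(L_{k_i})=L_{q_{n_i}}$. Its size tends to $0$ for the same reason, because $q_n-q_{n-1}\to\infty$.

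In both cases the sets $\psi(f^b(L_{k_i})\setminus H)$ have diameters tending to $0$, and their closures meet $\partial\D$. This proves the first claim. If $H$ is locally connected, then $\psi^{-1}$ extends continuously to $\partial\D$. Since $L_k\setminus H$ is dense in $L_k$, we get $\diam f^b(L_{k_i})\to0$.
\end{proof}

Say that $z$ \emph{has address} $w$ if $w$ is finite and $z\in B_w$, or if $w$ is infinite and $z=e_w$.

\begin{lemma}\label{lem:cases}
Suppose $z_i\to z$ and each $z_i$ has an address. After passing to a subsequence, one of the following holds:
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item $z$ and all $z_i$ lie in one set $B_u$, where $u$ may be empty;
\item $z=e_w$ for an infinite address $w$, and $z_i\in L_{w|m_i}$ with $m_i\to\infty$;
\item $z_i\in L_{u,k_i}$ with $u$ fixed and $k_i\to\infty$, and the orbit of $z$ meets $H$.
\end{enumerate}
\end{lemma}

\begin{proof}
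By a diagonal argument, we may assume that the addresses are all equal to one finite word, or converge letter by letter to an infinite word, or begin with $(u,k_i)$ where $k_i\to\infty$. In the last case, apply Lemma~\ref{lem:young} to $f^{|u|}(z_i)\in L_{k_i}$.
\end{proof}

\subsection{Connectivity}

A compact metric space is locally connected at $z$ if every sequence tending to $z$ has a subsequence whose points are joined to $z$ by continua with diameters tending to $0$.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
By Lemma~\ref{lem:cases}, the set of points having an address is closed. It contains all iterated preimages of $c_0$, hence all of $\Jul_\theta$. Every bounded Fatou component is an iterated preimage of the Siegel disk, which lies in $H$. This proves (2).

If the orbit of $z$ avoids $H$, then only case (ii) of Lemma~\ref{lem:cases} can occur. The continua $L_{w|m_i}$ join $z_i$ to $z$ and shrink, which proves (3).

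By Theorem~\ref{thm:hedgehog}, $H$ and all bubbles are path connected, and so is their union. For an infinite $w$, join the root of $B_{w|m}$ to the root of $B_{w|(m+1)}$ inside $B_{w|m}$, for each $m$. By Lemma~\ref{lem:nested}, the concatenation of these paths converges to $e_w$. So $\Fil_\theta$ is path connected. In the Cremer case $\Jul_\theta=\Fil_\theta$ is full and has empty interior, so it contains no Jordan curve. This proves (4).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
The implication (1)$\Rightarrow$(3) is the theorem of Douady and Sullivan \cite[\S18]{Mil}. If (3) holds, then the postcritical set is $\partial Z$. So $H=\overline Z$ is a Jordan disk, and (2) holds.

Assume (2). Then every bubble is locally connected. Let $z_i\to z$ in $\Fil_\theta$, and apply Lemma~\ref{lem:cases}. In case (i), join $z_i$ to $z$ by small continua in $B_u$. In case (ii), use $L_{w|m_i}$. In case (iii), Lemma~\ref{lem:young} gives $\diam L_{u,k_i}\to0$. The roots of these limbs lie in $B_u$ and converge to $z$, so they can be joined to $z$ by small continua in $B_u$.

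Hence $\Fil_\theta$ is locally connected, and by Carath\'eodory's theorem so is $\Jul_\theta$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
For $\theta$ of sufficiently high type, Shishikura and Yang \cite{SY} proved that the Siegel disk, if it exists, is a Jordan domain, and that its boundary contains $c_0$ exactly when $\theta$ is Herman; see also \cite{Che}. With Theorem~\ref{thm:C}, this gives (1).

The equivalence in (2) is immediate from Theorem~\ref{thm:C}. For Herman $\theta$, the Siegel disk exists and has $c_0$ on its boundary, by Herman's theorem \cite{Her}.

A polynomial as in (3) is conjugate to $f_\theta$ or has a renormalization hybrid equivalent to $f_\theta$. Schleicher \cite{Sch} proved that a quadratic Julia set is locally connected if and only if the Julia set of its renormalization is.
\end{proof}

\subsection{Sharpness}

\begin{proposition}\label{prop:sharp}
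Fix $n\ge1$ and $a_1,\dots,a_n$, and put $q=q_n$. Let $\theta$ be of bounded type with these initial digits, and let $a_{n+1}\to\infty$.
\begin{enumerate}
\item Eventually $\size(L_{q+1})\gtrsim1$, whereas $\size(B_{q+1})\lesssim\lambda^n$.
\item For each fixed $m\ge2$, the hyperbolic diameter of $L_{q^m}$ tends to infinity.
\end{enumerate}
\end{proposition}

\begin{proof}
As $\theta\to p_n/q_n$, the map $f_\theta$ has a cycle $\mathcal O$ of exact period $q$ that tends to $0$. It avoids $H$ and the bubbles, so its points have infinite addresses. These addresses are unique, because for bounded type the limbs $L_k$ are pairwise disjoint \cite{Pe96}. By \eqref{eq:address}, $f$ lowers the first letter of an address by one, and deletes it if it was $1$. So $\mathcal O$ contains points $x'=e_{1,w}$ and $x=e_w$, where $w=(u,u,\dots)$ and $|u|=q$.

For fixed $m$, the root of $B_{u^m}$ is a preimage of $c_0$ of bounded order, so it stays away from $0$. The limb $L_{u^m}$ also contains $x$, which tends to $0$. Comparing with the metric of $\C\setminus\{0,c_0\}$, we see that the hyperbolic diameter of $L_{u^m}$ tends to infinity.

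Suppose $u$ has more than one letter. It is not constant, since $x$ has exact period $q$. Then $u^4$ has at least three ascents, which contradicts Theorem~\ref{thm:A}(2). So eventually $u=(q)$, and (2) follows.

Now $x'\in L_{1,q}$, so $\iota(x')\in L_{q+1}$ by \eqref{eq:address}. This point is close to $\iota(0)$, and $\dist(\iota(0),Z)\gtrsim1$ by Theorem~\ref{thm:bubble}(4). By Koebe's theorem, $|\psi(\iota(x'))|-1\gtrsim1$. Together with \eqref{eq:bubbledecay}, this proves (1).
\end{proof}

\appendix

\section{Harmonic measure}\label{sec:appendix}

For an interval $J\subset\R$, the number $\pi\,\omega(z,J)$ is the angle at which $J$ is seen from $z\in\UHP$. Its level curves are circular arcs equidistant from the geodesic over $J$. The following facts are Harnack's inequality and plane geometry.

\begin{lemma}\label{lem:elementary}
Let $0<\epsilon<\frac12$.
\begin{enumerate}
\item $\omega(z,J)\ge e^{-d(z,z')}\omega(z',J)$.
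\item If $x\in J$ and $0<y\le A|J|$, then $\omega(x+iy,J)\ge c(A)>0$.
\item If $\omega(z,J)\ge\epsilon$, then $\dist(z,J)\le|J|/\epsilon$.
\item If $\epsilon\le\omega(z,J)\le1-\epsilon$, then $z$ is $C(\epsilon)$-close to $x+i(0,|J|]$ for an endpoint $x$ of $J$.
\item If both $[x-r,x]$ and $[x,x+r]$ have harmonic measure at least $\epsilon$ from $z$, then $z$ is $C(\epsilon)$-close to $x+i(0,r]$.
\item If $\omega(z,J)>1-\epsilon$, then $\re z\in J$ and $\im z\le\tan(\pi\epsilon)\dist(\re z,\partial J)$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Transfer]\label{lem:transfer}
Let $g$ be a branch, let $J,J'$ be compact intervals, and let $0<c\le1$. Suppose $g(J)\subset J'\cup X$, where $X\subset\UHP$ and $\omega(\cdot,J')\ge c$ on $X$. Then
\[
\omega(g(z),J')\ge c\,\omega(z,J)\qquad\text{for all }z\in\UHP .
\]
In particular, $c=1$ is allowed when $g(J)\subset J'$.
\end{lemma}

\begin{proof}
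Both sides are bounded harmonic functions of $z$. The inequality holds in the limit at every real point, except possibly at the endpoints of $J$ and at the finitely many points of $J$ mapped to endpoints of $J'$. Apply Lindel\"of's maximum principle.
\end{proof}

\begin{thebibliography}{BBCO}

\bibitem[BBCO]{BBCO} A.~Blokh, X.~Buff, A.~Ch\'eritat, L.~Oversteegen, \emph{The solar Julia sets of basic quadratic Cremer polynomials}, Ergodic Theory Dynam. Systems 30 (2010).

\bibitem[Che]{Che} D.~Cheraghi, \emph{Topology of irrationally indifferent attractors}, Ann. Sci. \'Ec. Norm. Sup\'er. (2025).

\bibitem[DLim]{DLim} D.~Dudko, W.~R.~Lim, \emph{Uniform bounds for bubbles of neutral quadratic polynomials}, arXiv:2609.15500.

\bibitem[DLL]{DLL} D.~Dudko, W.~R.~Lim, M.~Lyubich, \emph{Rigidity of the attractor of neutral renormalization}, arXiv:2609.37383.

\bibitem[DL22]{DL22} D.~Dudko, M.~Lyubich, \emph{Uniform a priori bounds for neutral renormalization}, arXiv:2210.09280.

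\bibitem[DL26]{DL26} D.~Dudko, M.~Lyubich, sequel to \cite{DL22} on sector renormalization, 2026; results quoted from \cite{DL22,DLim,Lim}.

\bibitem[ER]{ER} \emph{External rays at quadratic Cremer points}, arXiv:2612.46076.

\bibitem[Her]{Her} M.~Herman, \emph{Are there critical points on the boundaries of singular domains?}, Comm. Math. Phys. 99 (1985), 593--612.

\bibitem[JB]{JB} \emph{Jordan boundaries and radial derivative estimates for quadratic Siegel disks}, arXiv:2612.46913.

\bibitem[Lim]{Lim} W.~R.~Lim, \emph{Lebesgue measure of the postcritical set of neutral quadratic polynomials}, arXiv:2609.35563.

\bibitem[Mil]{Mil} J.~Milnor, \emph{Dynamics in one complex variable}, 3rd ed., Princeton University Press, 2006.

\bibitem[Pe96]{Pe96} C.~L.~Petersen, \emph{Local connectivity of some Julia sets containing a circle with an irrational rotation}, Acta Math. 177 (1996), 163--224.

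\bibitem[PZ04]{PZ04} C.~L.~Petersen, S.~Zakeri, \emph{On the Julia set of a typical quadratic polynomial with a Siegel disk}, Ann. of Math. 159 (2004), 1--52.

\bibitem[Sch]{Sch} D.~Schleicher, \emph{On fibers and renormalization of Julia sets and Multibrot sets}, arXiv:math/9902156.

\bibitem[SY]{SY} M.~Shishikura, F.~Yang, \emph{The high type quadratic Siegel disks are Jordan domains}, arXiv:1608.04106.

\bibitem[Y99]{Y99} M.~Yampolsky, \emph{Complex bounds for renormalization of critical circle maps}, Ergodic Theory Dynam. Systems 19 (1999), 227--257.

\end{thebibliography}

\end{document}
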